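\documentclass[12pt]{amsart}
\usepackage{amstext,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\res{{\bf k}}
\def\m{{\bf m}}
\def\n{{\bf n}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fp{{\mathfrak p}}
\def\ft{{\mathfrak t}}
\def\Sys{{\mathcal S}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\len{\operatorname{length}}
\def\Ann{\operatorname{Ann}}
\def\Hom{\operatorname{Hom}}
\def\gr{\operatorname{gr}}

\begin{document}
\title[Hilbert functions of curve singularities]
{THE HILBERT FUNCTIONS OF CURVE SINGULARITIES ARE UNIVERSAL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification, 13D40, 13H10, 14H20}
\maketitle

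\tableofcontents

\section*{Introduction}

Macaulay's theorem describes the Hilbert functions of standard graded algebras by
binomial inequalities that do not depend on the ground field. The same is true for
Cohen-Macaulay graded algebras and for finite sets of points, see \cite{Sta78},
\cite{GMR83}. It is a long-standing problem to find such a description for
Cohen-Macaulay local rings, and it is open already for curve singularities.

Elias characterized the Hilbert \emph{polynomials} of curve singularities by explicit
inequalities, \cite{Eli90}. In \cite{Eli07} he constructed a moduli scheme for the curve
singularities with a given Hilbert polynomial and stratified it by the Hilbert function.
He points out there that it is not known which Hilbert \emph{functions} are admissible,
that is, which strata are nonempty. These functions are non-decreasing in embedding
dimension three, \cite{Eli93}. In general they can decrease, \cite{HW75}, \cite{GR83},
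even for Gorenstein curves, \cite{OST17}. Complete lists are known only in special cases,
see for instance \cite{ERV14}.

The main purpose of this paper is to prove that no description of Macaulay's type exists.

\medskip
\noindent{\bf Theorem \ref{main}.} {\it For every finite system $\Sys$ of polynomial
equations with integer coefficients there is a function $H:\mathbb N\to\mathbb N$ such
that, for every infinite field $\res$, $H$ is the Hilbert function of a curve singularity
over $\res$ if and only if $\Sys$ has a solution in $\res$.}

\medskip
Hence the admissible functions depend on the characteristic: any finite set of primes,
or its complement, is the set of characteristics in which some function occurs. Moreover
$H$ can be computed from $\Sys$, so a decision procedure for the admissible functions over
$\mathbb Q$ would solve Hilbert's tenth problem over $\mathbb Q$.

The key step is Theorem~\ref{reduction}: the problem for curve singularities contains
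Stanley's problem of describing the Hilbert functions of graded Artinian Gorenstein
algebras. The difficulty is that the tangent cone of a curve singularity may have a large
embedded component, so that Gotzmann-type arguments only see Hilbert polynomials. We use
a very large embedded component to force the curve to approximate an unmixed ring of
multiplicity two. A length count in the canonical module of a linked curve then produces
a Gorenstein algebra.

Several ingredients are classical: the constructions of von Staudt, as used by Mn\"ev
\cite{Mne88}; the trivial extensions of Stanley \cite{Sta78}; linkage \cite{PS74}; and
ultraproducts of local rings \cite{Sch10}. The ring of Lemma~\ref{typetwo} is a
one-dimensional variant of the cohomological blow-up of \cite{IMMSW}. As in
\cite{Eli07}, curve singularities need not be reduced. Our examples are non-reduced and
have large embedding dimension; we do not treat reduced curves or a fixed embedding
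dimension.

\medskip
The paper is organized as follows. In Section~\ref{model} we attach functions $H_D$ to a
symmetric sequence $h$, and we realize them by curves when $h$ is a Gorenstein sequence.
In Section~\ref{trunc} we prove the converse for large $D$. In Section~\ref{weights} we
encode $\Sys$ in a weighted Gorenstein algebra and show how to read the weights from the
slopes of a sheaf. In Section~\ref{gorseq} we encode these slopes in a Gorenstein
sequence. Section~\ref{strata} contains the main theorem and its consequences.

\section{The curve singularity attached to a Gorenstein algebra.}\label{model}

All ground fields are infinite. A curve singularity over $\res$ is a one-dimensional
Cohen-Macaulay quotient of a power series ring over $\res$. For a finite module $M$ over
a local ring $(A,\m)$ we put $H_M(i)=\len(\m^iM/\m^{i+1}M)$. A Gorenstein sequence over
$\res$ is the Hilbert function of a standard graded Artinian Gorenstein $\res$-algebra.
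Numerical functions vanish at negative integers. We use the theorems of Macaulay, Green
and Gotzmann (persistence and regularity), see \cite{BH98}, Sections 4.2 and 4.3.

In Sections~\ref{model} and~\ref{trunc} we fix a symmetric sequence of non-negative
integers $h=(h_0,\dots,h_\tau)$ with $h_0=1$ and $n=h_1\ge2$. We set $|h|=\sum h_i$ and
\begin{gather*}
N=n+2,\qquad L=n(\tau+2)-\tau,\qquad \theta=2L+\tau-1,\\
c=4L+2,\qquad \sigma=(N-1)(c-1),\qquad d=\sigma-\theta>c,\\
q(T)=(1+\dots+T^{\tau+2})^n(1+\dots+T^{L-1})+T^L\sum h_iT^i .
\end{gather*}
Put $e=q(1)$ and $\varepsilon=q'(1)$. The two summands of $q$ are symmetric about
$\theta/2$ and $(\theta+1)/2$ respectively, so
\begin{equation}\label{eps}
2\varepsilon=\theta e+|h|.
\end{equation}
Let $s(i)=\binom{i+N-1}{N-1}$ and $\sum\alpha(i)T^i=q(T)/(1-T)$. Then $\alpha(i)=s(i)$ for
$i\le\tau+2$, and $\alpha(i)=e$ for $i\ge\theta$. For $i\ge0$ let $\iota(i)$ be the
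dimension in degree $c+i$ of an ideal generated by a regular sequence of $N-1$ forms of
degree $c$ in $N$ variables. We define
$$b(i)=s(i)+\iota(i-1)+\alpha(i-1)+h_{i-1}.$$
For large $i$ this is the polynomial $P(i)=s(i)+s(i+c-1)-c^{N-1}+e$. It is a Hilbert
polynomial, being that of the trivial extension of the polynomial ring by such an ideal,
plus $e$.

Fix $t\ge\theta$, at least the Gotzmann number of $P$, such that $b(i)=P(i)$ for $i\ge t$.
Fix $r\ge\sigma+c^{N-1}+L+\tau$ such that $r_0:=r+c-d\ge2t$. We put
$$\beta(i)=b(i)\ \ (i\le r_0),\qquad \beta(i)=b(i)-e\ \ (r_0<i\le r),\qquad
\beta(i)=0\ \ (i>r).$$

\begin{definition}
For a large integer $D$ we set $\mu=\lfloor D^{N-5/2}\rfloor$ and
$$H_D(i)=b(\min\{i,D\})+\mu\,\beta(i-1).$$
\end{definition}

\begin{lemma}\label{typetwo}
Assume that $h$ is the Hilbert function of a graded Gorenstein algebra
$T=\res[y_1,\dots,y_n]/J$. Let $S=\res[[x,y_1,\dots,y_n,z]]$, with maximal ideal $\n$, and
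put $\fp=(y_1,\dots,y_n,z)$, $\fc=(y_1^c,\dots,y_n^c,z^c)$. There is an ideal $I$ with
$\fc\subset I\subset\fp^c$ such that $x$ is $S/I$-regular and
\begin{enumerate}
\item $S\ltimes I$ has Hilbert function $b$,
\item $S/\n^{r+1}\ltimes I/(I\cap\n^{c+r})$ has Hilbert function $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_0=\res[y]/(y_1^{\tau+3},\dots,y_n^{\tau+3})$, with socle functional $\Phi$. Then
$(0:_{C_0}J)=aC_0\cong T$ for a form $a$ of degree $L$, and $a\in J$ since $L>\tau$. The
ring
$$A'=C_0[x,z]/(Jz^L,\ z^{L+1}-xa)=\bigoplus_{j<L}C_0[x]z^j\ \oplus\ T[x]z^L$$
is free over $\res[x]$ and has Hilbert function $\alpha$. In its canonical module
$\omega=\Hom_{\res[x]}(A',\res[x])$ consider the elements
$$g\Big(\sum c_jz^j\Big)=\Phi(c_{L-1}),\qquad f\Big(\sum c_jz^j\Big)=\Phi(ac_L),$$
of degrees $-\theta$ and $-\theta+L-1$. For $i<L$ the functional $z^ig$ is
$\Phi(c_{L-1-i})$. Moreover $z^Lg=xf$, $zf=ag$ and $Jf=0$. Hence $\omega=A'g\oplus Tf$ as
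vector spaces, and $\n^i\omega=\n^ig\oplus(y)^iTf$. So $H_\omega(i)=\alpha(i)+h_i$.

We have $z^{2L+1}=0$ in $A'$, so the completion of $A'$ is $S/I'$ with $\fc\subset I'$.
Put $I=(\fc:I')$. Then $x$ is $S/I$-regular and
$$I\subset\fc:(y_1^{2L+1},\dots,y_n^{2L+1},z^{2L+1})
=\fc+(y_1\cdots y_nz)^{2L+1}S\subset\fp^c .$$
The module $I/\fc$ is the completion of $\omega(-\sigma)$. In it $g$ has degree $d$, and
$Tf$ lies in degrees less than $c+r$. Since
$\fc\cap\n^iI\subset\fc\cap\n^{c+i}=\n^i\fc$, we get $H_I(i)=\iota(i)+\alpha(i)+h_i$.
Dividing by $I\cap\n^{c+r}$ removes $\iota(i)$ for $i\ge r$ and $\alpha(i)$ for $i\ge r_0$.
This proves (1) and (2).
\end{proof}

\begin{proposition}\label{exist}
For $D\gg0$ and every $\res$, if $h$ is a Gorenstein sequence over $\res$ then $H_D$ is the
Hilbert function of a curve singularity over $\res$.
\end{proposition}

\begin{proof}
We take $D>2r+\sigma+c$, so that $\fp^{D-r}\subset\fc$. The ring
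$$A_0=S/\fp^{D+1}\ltimes I/\fp^{D+c}$$
is a curve singularity with parameter $x$. By the computation in Lemma~\ref{typetwo} its
Hilbert function is $b(\min\{i,D\})$. Let $\m_0$ be its maximal ideal.

Write $w=(y_1,\dots,y_n,z)$. Since $\mu=o(D^{N-2})$, for large $D$ we can choose exponents
$\gamma_{lj}\in\mathbb N^{N-1}$, for $1\le l\le\mu$ and $0\le j\le r$, with
$|\gamma_{lj}|=D-r+j$ and such that any two of them differ by more than $r+c$ in some
coordinate. Put
$$u_l=\sum_{j=0}^r w^{\gamma_{lj}}x^{-j-1}\in A_0[1/x],\qquad
U=\sum_l A_0u_l,\qquad A=A_0+U.$$
Then $U^2=0$, so $A$ is a curve singularity, and its maximal ideal $\m$ satisfies
$\m^i=\m_0^i+\m_0^{i-1}U$.

By the choice of the exponents, the polar parts arising from different $\gamma_{lj}$ cannot
cancel. For $\varphi\in S$, the product $\varphi u_l$ has no pole modulo $\fp^{D+1}$ if and
only if $\varphi\in\n^{r+1}$. For $\varphi\in I\subset\fp^c$, it has no pole modulo
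$\fp^{D+c}$ if and only if $\varphi\in\n^{c+r}$; it then lies in $I/\fp^{D+c}$, because $x$
is $S/I$-regular. Hence $A/A_0$ is the direct sum of $\mu$ copies of the ring in
Lemma~\ref{typetwo}~(2).

An element of $A_0\cap\m_0^{i-1}U$ has its first component in $\n^i$ and its second
component in $\fp^{D-r}\cap\n^{c+i-1}\subset\n^{i-1}\fc$. So $\m^i\cap A_0=\m_0^i$, and
$H_A(i)=H_{A_0}(i)+H_{A/A_0}(i-1)=H_D(i)$.
\end{proof}

\section{Truncations of the curves with Hilbert function $H_D$.}\label{trunc}

The purpose of this section is to prove the following result.

\begin{theorem}\label{reduction}
For $D\gg0$ and every infinite field $\res$, $H_D$ is the Hilbert function of a curve
singularity over $\res$ if and only if $h$ is a Gorenstein sequence over $\res$.
\end{theorem}

Let $(A,\m)$ be a curve singularity with $H_A=H_D$. The constants in $O(\cdot)$ do not
depend on $D$, $\res$ or $A$.

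We have $H_A(i)=P(i)$ for $r+2\le i\le D$. By Gotzmann's theorems, the equations of degree
$r+2$ of $\gr_\m A$ define a saturated graded algebra $R$ with Hilbert polynomial $P$. Its
ideal is $t$-regular, and $R_i=\gr^i_\m A$ for $r+2\le i\le D$.

Let $x\in\m$ be general. Since $H_A(D)$ is the multiplicity, $\m^{D+1}=x\m^D$. We filter
$A[1/x]$ by
$$F^i=x^{i-D}\m^D,\qquad i\in\mathbb Z.$$
This filtration is multiplicative, does not depend on $x$, and satisfies $\m^i\subset F^i$
for $i\ge0$. Let $\overline G$ be the image of $\gr_\m A$ in $\gr_FA[1/x]$. Since $x$ is
$R$-regular, $\gr_\m A\to\overline G$ is injective in degrees $\ge r+2$, and
$\overline G_i=R_i$ for $i\le D$. In particular
\begin{equation}\label{strict}
\m^{r+2}\cap F^i=\m^i\qquad(i\ge r+2).
\end{equation}
We put
$$\fa=A\cap F^{D-r-1},\qquad B_D=A/\fa,\qquad T_D=\fa/\m^{D-r-1}.$$
Notice that $T_D$ is a module over $B_D/\m^{r+1}B_D$.

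\begin{lemma}\label{nearfree}
For large $D$ the following hold.
\begin{enumerate}
\item $\len(T_D/\m^iT_D)=\mu\sum_{j<i}\beta(j)+O(1)$ for all $i$.
\item $H_{B_D}(i)=b(i)$ for $i\le D-r-2$, and $\gr^i B_D=R_i$ for $t\le i\le D-r-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $x$ embeds the socle of $\gr_FA[1/x]/\overline G$ in degree $i$ into the
socle of $\overline G/x\overline G$ in degree $i+1$. By the regularity of $R$, this socle
vanishes for $t\le i\le D-2$. By \eqref{strict}, $\gr_FA/\overline G$ is killed by
$\overline G_{r+1}$. Hence $\gr^i_FA=R_i$ for $t\le i\le D-r-2$, and
$$A\cap F^i=\m^i+\fa\qquad(t\le i\le D-r-1).$$
This gives (2) in degrees $\ge t$. Since $x$ is regular on $\gr_FA$, it also gives
$\len(B_D/\m^t)\le tP(t)$ and the injectivity of $x^t:B_D/\m^t\to B_D/\m^{2t}$.

Write $\m=\mathfrak v+\fa$, where $\mathfrak v$ has $O(1)$ generators, so that
$\m^{i+1}=\mathfrak v^{i+1}+\m^i\fa$. For $i\le r+1$ the module
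$(\fa\cap\m^{i+1})/(\m^i\fa+\m^{D-r-1})$ embeds in $\m^{i+1}/(\m^i\fa+\m^{r+2})$, which has
length $O(1)$. Therefore $\len(T_D/\m^iT_D)=\len(A/\m^{i+1})+O(1)$. This proves (1).

By (1), $T_D=\Phi/\K$ with $\Phi$ a free $B_D$-module of rank $\mu+O(1)$. For
$t\le i\le r_0$ both $\Phi$ and $T_D$ have Hilbert function $\mu P(i)+O(1)$. So
$(\K\cap\m^t\Phi)/(\K\cap\m^{2t}\Phi)$ has length $O(1)$, and multiplication by $x^t$ embeds
$\K/(\K\cap\m^t\Phi)$ in it. Thus $H_{T_D}(i)=\mu H_{B_D}(i)+O(1)$ for $i<t$. Comparing
with (1) we get $H_{B_D}(i)=b(i)$.
\end{proof}

Suppose now that for infinitely many $D$ we are given such a curve over a field $\res_D$.
Fix a non-principal ultrafilter on these integers; all limits are taken along it. Let
$\res^*$ be the ultraproduct of the $\res_D$, and let $B$ be the inverse limit over $i$ of
the ultraproducts of the rings $B_D/\m^i$. By Lemma~\ref{nearfree}, $B$ is a complete
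Noetherian local $\res^*$-algebra with $H_B=b$. It has dimension $N$ and multiplicity two.

Choose a minimal reduction $(x_1,\dots,x_N)$ of its maximal ideal $\m_B$ and put
$S=\res^*[[x_1,\dots,x_N]]$, with maximal ideal $\n$. Then $B$ is finite of rank two over
$S$. An element $a\in B$ is represented, modulo any fixed power of $\m_B$, by elements
$a_D$. Consider the ideal
$$\fb=\{a\in B:\ \len(a_DT_D)=o(\mu)\}\supset\m_B^{r+1}.$$
The module $T_D$ has $\mu+O(1)$ generators and $\fb$ is finitely generated. So
Lemma~\ref{nearfree}~(1) yields
\begin{equation}\label{lower}
\len(B/\fb)\ge\sum_i\beta(i),\qquad
\len((\m_B^r+\fb)/\fb)\ge\beta(r),\qquad \fb\subset\m_B^{r_0+1}.
\end{equation}
For the inclusion, notice that
$\len(B/(\fb+\m_B^{r_0+1}))\ge\sum_{i\le r_0}\beta(i)=\len(B/\m_B^{r_0+1})$.

\begin{lemma}\label{negligible}
Let $\gamma\in S$ be nonzero of order $v$. If $a\in B$ and $\gamma a\in\m_B^{v+r+1}$, then
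$a\in\fb$.
\end{lemma}

\begin{proof}
For almost all $D$ we have $\gamma_Da_D\in F^{v+r+1}$. So multiplication by $a_D$ on
$F^{D-r-1}/\m^{D-r-1}\supset T_D$ kills the image of $\gamma_DF^{D-r-1-v}$. Let $\gamma^*$
be the initial form of $\gamma_D$, and take $x$ general in the span of the $x_{i,D}$.
Identifying $\gr_F^{D-j}A[1/x]$ with $R_D$ by means of $x^j$, we get
$$\len(a_DT_D)\le\sum_{j=1}^{r+1}\dim\big(R/(x^j,\gamma^*)\big)_D .$$
By Lemma~\ref{nearfree}~(2), $R$ has $O(1)$ generators, of bounded degrees, over the
polynomial ring in the $x_{i,D}$. In this polynomial ring $x^j,\gamma^*$ is a regular
sequence. Hence the sum is $O(D^{N-3})=o(\mu)$.
\end{proof}

\begin{proposition}\label{ideal}
There is a quotient $C$ of $S$ by $N-1$ elements of order $c$ whose initial forms are a
regular sequence, and an ideal $M\subset C$, such that
\begin{enumerate}
\item $H_M(i)\le\alpha(i)+h_i$ for all $i$, with equality for $i<r_0$,
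\item $\len(M/(M\cap\n^{c+r}C))\ge er_0-\varepsilon+|h|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ft$ be the $S$-torsion of $B$ and put $B'=B/\ft$. By Lemma~\ref{negligible},
$\ft\subset\fb$. So by \eqref{lower}, $H_{B'}\le b$ with equality in degrees $\le r_0$.

The ring $S$ is a direct summand of $B'$, \cite{Hoc73}. Hence $B'=S\oplus I\zeta$, where
$\zeta\in B'\otimes\operatorname{Frac}(S)$ and $I$ is an ideal whose elements have no common
factor. It follows that $\zeta^2\in S+S\zeta$. We have $I\neq S$ because $H_{B'}(1)=2N+1$.
So $\m_{B'}^i=\n^i\oplus\n^{i-1}I\zeta$ for $i\geq 1$, and
$$H_I(i)\le\iota(i)+\alpha(i)+h_i,\qquad\text{with equality for }i<r_0 .$$

Let $\gamma\in I$ have minimal order $c'$. Then $\gamma S\cap\n^iI=\gamma\n^i$, so
$H_I(i)=s(i)+H_{I/\gamma S}(i)$. The ideal $I/\gamma S$ of $S/\gamma S$ contains a
non-zero-divisor, so it has multiplicity $c'$. Comparing Hilbert polynomials we get
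$c'\le c$.

For $\varphi\in I\cap\n^{c'+r}$ we have
$\gamma\cdot\varphi\zeta=\varphi\cdot\gamma\zeta\in\m_{B'}^{c'+r+1}$. We multiply by a
nonzero element of $S$ that kills $\ft$ and apply Lemma~\ref{negligible}. This shows that
$\varphi\zeta\in\fb/\ft$. Thus $B/\fb$ is a quotient of
\begin{equation}\label{quot}
S/\n^{r+1}\ \oplus\ I/(I\cap\n^{c'+r}).
\end{equation}

Let $U$ be the ideal generated by the initial forms of degree $c'$ of $I$. From the second
inequality in \eqref{lower} we get
$$\dim U_{c'+r-1}\ge\iota(r-1)=s(c+r-1)-c^{N-1}.$$
Since $r\ge c^{N-1}$, this forces $c'=c$. By Macaulay's theorem it also forces $U$ to have
height at least $N-1$. So $I$ contains an ideal $\fc$ generated by $N-1$ elements whose
initial forms are a regular sequence of degree $c$.

Put $C=S/\fc$ and $M=I/\fc$. We have $\fc\cap\n^{c+i}=\n^i\fc$, so $H_M=H_I-\iota$. This
gives (1). The first inequality in \eqref{lower}, together with \eqref{quot}, shows that the
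length in (2) is at least $|h|+\sum_{i<r_0}\alpha(i)=|h|+er_0-\varepsilon$.
\end{proof}

\begin{proposition}\label{gorenstein}
$h$ is a Gorenstein sequence over $\res^*$.
\end{proposition}

\begin{proof}
{\bf Step 1.} There are generators $g,f$ of $M$ such that $H_{M/Cg}=h$ and $H_{Cg}=\alpha$.

Let $G=\gr_\n S$. For a subspace $V\subset G_i$ we have
$\dim G_1V/s(i+1)\ge\dim V/s(i)$, with equality only if $V=0$ or $V=G_i$. Indeed, we may
assume that $V$ is spanned by monomials. Count the pairs $(u,x_ju)$, with $u\in V$ a
monomial, weighted by the exponent of $x_j$ in $x_ju$. This gives
$(i+N)\dim V\le(i+1)\dim G_1V$. Equality means that $V$ contains all the divisors of degree
$i$ of the monomials of $G_1V$.

Write $\gr M=G^2/\K$. Then $\dim\K_i=s(i)$ for $i=\tau+1,\tau+2$. Apply the inequality to
the image and to the kernel of the first projection of $\K_{\tau+1}$. We find that either
$\K_{\tau+1}=0\oplus G_{\tau+1}$, or $\K$ is, in these two degrees, the graph of a map that
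commutes with the variables. Such a map is a scalar. So for suitable generators $g,f$ we
have $\K_{\tau+1}=G_{\tau+1}f$, and then $\K_i\subset G_if$ for $i\le\tau+1$.

It follows that $\n^{\tau+1}M=\n^{\tau+1}g$ and that $Cg\cap\n^iM=\n^ig$ for all $i$. Hence
$H_{M/Cg}=h$, and $H_{Cg}\le\alpha$ with equality in degrees $<r_0$.

The ring $A'=C/\Ann(g)\cong Cg$ is Cohen-Macaulay of dimension one. Its Hilbert function is
therefore bounded by its multiplicity, and is constant once it reaches it. Since
$H_{A'}(\theta)=e$, we get $H_{A'}=\alpha$. So $A'$ has Hilbert coefficients $e$ and
$\varepsilon$.

\smallskip
{\bf Step 2.} $M$ is the canonical module $\omega=(0:_C\Ann(g))$ of $A'$.

We have $M\subset\omega$, because $M/Cg$ has finite length. Let $x\in\n$ be general, and let
$\widehat C$ and $\widehat A$ be the blow-up rings of $C$ and $A'$. The ring $\gr C$ is a
complete intersection with $h$-vector of degree $\sigma$. So $\n^jC=x^j\widehat C$ for
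$j\ge\sigma$, and $\len(C/\n^\sigma C)=\len(\widehat C/C)$. Since $C$ is Gorenstein, its
conductor $(C:\widehat C)$ is thus $\n^\sigma C$. For $j=c+r$ we obtain
$$\omega\cap\n^jC=\omega\cap(C:x^{\sigma-j}\widehat C)=(\omega:x^{\sigma-j}\widehat A).$$
By canonical duality and \eqref{eps},
$$\len(\omega/(\omega\cap\n^jC))=\len(x^{\sigma-j}\widehat A/A')
=e(r_0-\theta)+\varepsilon=er_0-\varepsilon+|h| .$$
Proposition~\ref{ideal}~(2) now gives $\omega=M+(\omega\cap\n^jC)$. Since $j>\sigma$, we
have $\omega\cap\n^jC\subset x\omega$. So $\omega=M$ by Nakayama's lemma.

\smallskip
{\bf Step 3.} Let $T=\omega/A'g$. Applying $\Hom_{A'}(-,\omega)$ to
$0\to A'g\to\omega\to T\to0$ we get $\operatorname{Ext}^1(T,\omega)\cong T$. Thus $T$ is
cyclic and isomorphic to its Matlis dual, so it is an Artinian Gorenstein local ring, with
Hilbert function $h$. Since $h$ is symmetric, the inclusions
$\n^{\tau+1-i}T\subset(0:_T\n^i)$ are equalities. Hence $\gr T$ is Gorenstein; this last
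observation is from \cite{Wat89}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
One implication is Proposition~\ref{exist}. Suppose that the other fails for infinitely many
$D$, over fields $\res_D$. By Proposition~\ref{gorenstein}, $h$ is a Gorenstein sequence
over $\res^*$. This is a first-order property of the field. By \L o\'s's theorem it holds
for almost all $\res_D$, a contradiction.
\end{proof}

\section{Weighted Gorenstein algebras.}\label{weights}

The notation of Sections~\ref{weights} and~\ref{gorseq} is independent of the previous one.
We fix a finite system $\Sys$ of polynomial equations over $\mathbb Z$. First we recall von
Staudt's construction.

\begin{lemma}\label{staudt}
There are a finite set $E$, a family $\mathcal A$ of subsets covering $E$, and integers
$r_A\in\{2,3\}$ for $A\in\mathcal A$, not all equal to $2$, with the following property. For
every field $K$, the system $\Sys$ has a solution in $K$ if and only if there are nonzero
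vectors $v_i\in K^3$, $i\in E$, with $\dim\langle v_i: i\in A\rangle=r_A$ for all $A$.
\end{lemma}

\begin{proof}
Rewrite $\Sys$ with equations $a+b=c$ and $ab=c$ among unknowns and the constant $1$. Four
points of $\mathbb P^2$ in general position can be taken to be $e_1,e_2,e_3$ and $(1:1:1)$.
Intersections of lines give $(1:0:1)$, $(0:1:1)$ and $O=(1:-1:0)$.

An unknown $a$ is a point $P_a=(a:0:1)\ne e_1$ of the line $e_1e_3$. Let $Q_a$ be the
intersection of $e_2e_3$ and $OP_a$. Let $T_{ab}=(a:b:1)$ be the intersection of $e_2P_a$
and $e_1Q_b$. Then $a+b=c$ if and only if $T_{ab},P_c,O$ are collinear, and $ab=c$ if and
only if $e_3,T_{1b},T_{ac}$ are collinear. Each collinear triple used here contains two
distinct points. So all the conditions prescribe a rank.
\end{proof}

Let $0=\omega_1<\omega_2\le\dots\le\omega_{\rho-1}<\omega_\rho=W$ be integers, called
weights. Suppose that each weight $\omega$ has a degree $\deg\omega\in\{0,\dots,4\}$. A
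$K$-algebra is \emph{of type $\Omega=(\omega_a)$} if it is a $\mathbb Z$-graded Gorenstein
algebra $\Gamma$, with a homogeneous basis of weights $\omega_1,\dots,\omega_\rho$, which is
generated by the $\Gamma_\omega$ with $\deg\omega=1$.

\begin{proposition}\label{type}
There is an $\Omega$ such that, for every field $K$, an algebra of type $\Omega$ exists over
$K$ if and only if $\Sys$ has a solution in $K$. Moreover:
\begin{itemize}
\item $\Omega$ is symmetric under $\omega\mapsto W-\omega$;
\item the degree is a non-decreasing function of the weight, it is additive whenever the sum
of two weights is a weight, and $\deg W=4$;
\item $0$ is the only weight of degree zero.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the lattice with basis $\xi$, $\epsilon_i$ ($i\in E$), $\zeta_A$
($A\in\mathcal A$), all of degree one, and $\pi$, of degree four. For $i\in A$ we prescribe
the dimensions
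$$\begin{array}{c|cccccccc}
\lambda&0&\xi&\epsilon_i&\zeta_A&\xi+\epsilon_i&\xi+\zeta_A&\epsilon_i+\zeta_A&
\xi+\epsilon_i+\zeta_A\\ \hline
\dim&1&3&1&1&1&r_A&1&1
\end{array}$$
We prescribe the same dimension at $\pi-\lambda$ as at $\lambda$, and zero elsewhere. Let
$\Sigma$ be the support of this function.

A multigraded Gorenstein algebra generated in degree one with these dimensions has
generators $X_1,X_2,X_3$, $Y_i$, $Z_A$, $U_{iA}$, of multidegrees $\xi$, $\epsilon_i$,
$\zeta_A$, $\pi-\xi-\epsilon_i-\zeta_A$. The only monomials of multidegree $\pi$ are the
$X_lY_iZ_AU_{iA}$. So the algebra is determined by the vectors $v_{iA}\in K^3$ whose
coordinates are the values of the socle functional on these monomials.

For arbitrary vectors $v_{iA}$, the associated Gorenstein algebra has dimension
$$\dim\langle v_{iA}\rangle,\qquad \dim\langle v_{iA}:A\ni i\rangle,\qquad
\dim\langle v_{iA}:i\in A\rangle$$
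at $\epsilon_i+\zeta_A$, $\xi+\epsilon_i$ and $\xi+\zeta_A$ respectively. Hence it has the
prescribed dimensions if and only if the $v_{iA}$ are nonzero multiples of vectors $v_i$ as
in Lemma~\ref{staudt}.

Finally, take an integral linear form $\psi$ that is injective on $\Sigma+\Sigma$. Give
$\lambda\in\Sigma$ the weight $M\deg\lambda+\psi(\lambda)$, with $M\gg0$, repeated according
to the prescribed dimension. By injectivity, an algebra of the resulting type is graded by
the lattice.
\end{proof}

We fix this $\Omega$ and an integer $\delta\ge4$ such that
\begin{equation}\label{delta}
\rho\Big(\rho+\binom{\delta+3}{3}\Big)\Big(1-\frac1W\Big)^\delta<1 .
\end{equation}
Let $S=\res[x_0,\dots,x_\delta]$ and $s(i)=\binom{i+\delta}{\delta}$. For a positive integer
$C$ we put
$$p(i)=\sum_a s(i+C\omega_a),\qquad r(i)=\sum_{\deg\omega_a\le i}s(i+C\omega_a).$$

The \emph{slopes} $\mu_1\le\mu_2\le\cdots$ of a torsion-free sheaf $\mathcal F$ on
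$\mathbb P^\delta$ are the slopes of its Harder-Narasimhan factors, each repeated according
to its rank. We need two results that hold in all characteristics.
\begin{enumerate}
\item[(S1)] On $\mathbb P^\delta$, the tensor product of two slope semistable sheaves is
slope semistable modulo torsion. In positive characteristic, semistable sheaves on
$\mathbb P^\delta$ are strongly semistable, \cite{MR83}, and \cite{RR84}, \cite{Lan04a}
apply.
\item[(S2)] $h^0(\mathcal F)\le\sum_a(\mu_a+\kappa)_+^\delta/\delta!$, where $\kappa\ge0$
depends only on $\delta$ and on the rank. This is Langer's bound, \cite{Lan04b}, applied to
the Harder-Narasimhan factors.
\end{enumerate}
We fix $\kappa$ valid for all ranks $\le\rho^2$, and we put
$\kappa'=\rho(\kappa+\rho^2)+1$.

Let $R\supset S$ be a standard graded algebra that is finite and torsion-free of rank $\rho$
over $S$. We denote by $\E$ the associated sheaf of algebras on $\mathbb P^\delta$, by
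$\mu_a$ its slopes, and by $\Lambda$ its generic fiber, an algebra over
$K=\res(\mathbb P^\delta)$.

\begin{proposition}\label{recognize}
For $C\gg0$ and every $\res$, the system $\Sys$ has a solution in $\res$ if there is such an
$R$ satisfying
\begin{enumerate}
\item[(a)] $\Lambda$ is Gorenstein;
\item[(b)] $\mu_1>-\rho$, $\sum\mu_a\le C\sum\omega_a$, and for all integers
$0\le\theta\le CW$
$$\sum\min\{C\omega_a,\theta\}\le\sum\min\{\mu_a,\theta\}+\kappa';$$
\item[(c)] $\dim R_4\ge p(4)$ and $\dim R_1-r(1)\le\dim R_4-p(4)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $C\to\infty$. By (b) we may assume that
$\mu_a/C\to\nu_a\ge0$, and then $\sum(\nu_a-\theta)_+\le\sum(\omega_a-\theta)_+$ for all
$\theta\ge0$. By (c) and (S2), $\sum\omega_a^\delta\le\sum\nu_a^\delta$. Since
$$\nu^\delta=\delta(\delta-1)\int_0^\infty\theta^{\delta-2}(\nu-\theta)_+\,d\theta,$$
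all these inequalities are equalities. So $\nu_a=\omega_a$ for all $a$, and
$\dim R_4=p(4)+o(C^\delta)$.

For an integer $\omega$ let $\E^\omega$ be the Harder-Narasimhan step with slopes greater
than $C(\omega-1/2)$, and let $\Lambda^\omega$ be its generic fiber. For large $C$, (S1)
shows that $\Lambda^\omega\Lambda^{\omega'}\subset\Lambda^{\omega+\omega'}$. The associated
graded algebra $\Gamma$ has weights $\Omega$. By (a) and the symmetry of $\Omega$, the
inclusions $\Lambda^{W+1-\omega}\subset\Ann\Lambda^\omega$ are equalities. So $\Gamma$ is
Gorenstein.

Next we prove that $\Gamma$ is generated in degree one. Suppose that $\omega$ is a weight of
degree at least two and that $\Gamma_\omega$ is not spanned by products of elements of
positive weight. Then
$$\Lambda'=\Lambda^{\omega+1}+\sum_{0<\omega'<\omega}\Lambda^{\omega'}\Lambda^{\omega-\omega'}$$
is a proper subspace of $\Lambda^\omega$. Let $\E'\subset\E$ be the corresponding saturated
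subsheaf. Let $\mathcal T$ be the quotient of $(\E^1\otimes\E^1)/\text{torsion}$ by its step
with slopes greater than $C(\omega-1/2)$. By (S1), the product induces a map
$\mathcal T\to\E/\E'$, and the slopes of $\mathcal T$ are at most $C(\omega-1+o(1))$.

Let $\mathfrak N\subset R$ be the ideal defined by $\Lambda^1$. Then $R/\mathfrak N$ is
finite and birational over $S$, so it equals $S$. Hence
$R_4=S_4+S_3\mathfrak N_1+(\mathfrak N^2)_4$, and
$$\dim R_4\le s(4)+s(3)\dim\mathfrak N_1+h^0(\mathcal T(4))+h^0(\E'(4)).$$
By (c), $\dim\mathfrak N_1\le r(1)+o(C^\delta)$, and the weights of degree one are at most
$\omega-1$. We divide by $C^\delta/\delta!$ and use (S2) to get
$$\sum_a\omega_a^\delta\le\rho\,s(3)(\omega-1)^\delta+\rho^2(\omega-1)^\delta
+\sum_{\omega_a\ge\omega}\omega_a^\delta-\omega^\delta .$$
This contradicts \eqref{delta}.

Thus $\Gamma$ is of type $\Omega$, and $\Sys$ has a solution in $K$ by
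Proposition~\ref{type}. Since $\res$ is infinite, this solution specializes to a solution in
$\res$, a contradiction.
\end{proof}

\section{Gorenstein sequences.}\label{gorseq}

We fix $C$ as in Proposition~\ref{recognize}. Notice that $p$ is the Hilbert polynomial of
the standard graded algebra $S\ltimes\bigoplus_{a\ge2}S(C\omega_a)_{\ge1}$. We take an
integer $J\ge CW+4$, at least the Gotzmann number of $p$, and then $\sigma\gg J$. Put
$t=\lceil s(\sigma)/s(J)\rceil$, $\tau=\sigma+1$, and
\begin{gather*}
\lambda(i)=\sum_{a:\ \deg\omega_a\le i\le\sigma-4+\deg\omega_a}
\min\big\{s(i+C\omega_a),\ t\,s(\sigma-i+CW-C\omega_a)\big\},\\
h(i)=\lambda(i)+\lambda(\tau-i).
\end{gather*}
The sequence $h$ is symmetric, $h(0)=1$ and $h(1)\ge2$. For large $\sigma$ we have
$\lambda(i)=r(i)$ for $i\le\sigma-J-1$. Hence
\begin{align}
h(i)&=p(i)+p(\tau-i)&&(J+2\le i\le\sigma-J-1),\label{middle}\\
h(j+1)&=t\,m(j)+o(t)&&(0\le j\le J),\label{start}
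\end{align}
where $m(j)=\sum_{\deg\omega_a\le j}\min\{s(j+C\omega_a),s(J)\}$. Moreover $h(1)=t+r(1)$.

\begin{proposition}\label{gorexist}
If $\Sys$ has a solution in $\res$, then $h$ is a Gorenstein sequence over $\res$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be of type $\Omega$. The algebra $R$ with
$R_i=\bigoplus_{\deg\omega\le i}\Gamma_\omega\otimes S_{i+C\omega}$ is standard graded.
Choose $t$ general functionals on $S_{\sigma+CW}$. They define a compressed level algebra,
i.e. all the maps $S_j\to(S_{\sigma+CW-j}^*)^t$ have maximal rank, see \cite{Iar84},
\cite{FL84}.

We view them as functionals on $R_\sigma$ through its summand
$\Gamma_W\otimes S_{\sigma+CW}$. They define a level quotient $R''$ of $R$. The pairings
$\Gamma_\omega\times\Gamma_{W-\omega}\to\Gamma_W$ are perfect, so $R''$ has Hilbert function
$\lambda$. The trivial extension of $R''$ by its dual is a standard graded Gorenstein algebra
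with Hilbert function $h$, \cite{Sta78}.
\end{proof}

\begin{proposition}\label{gorconv}
For $J\gg0$, $\sigma\gg J$ and every $\res$, if $h$ is a Gorenstein sequence over $\res$ then
$\Sys$ has a solution in $\res$.
\end{proposition}

\begin{proof}
Let $A$ be a graded Gorenstein algebra with Hilbert function $h$. We will construct an
algebra $R$ as in Proposition~\ref{recognize}. In Steps 1 to 3 the estimates are for
$\sigma\to\infty$, uniformly in $A$ and $\res$. Put $n=J+3$ and $n'=\sigma-J-1$, so that
$n+n'=\tau+1$.

\smallskip
{\bf Step 1.} The ring $R'$.

Let $\ell$ be a general linear form, and put $\Delta p(i)=p(i)-p(i-1)$ and
$\eta(i)=\Delta p(i)-\dim(A/\ell A)_i$. By Gorenstein duality,
$$\dim(A/\ell A)_i-\dim(A/\ell A)_{\tau+1-i}=h(i)-h(i-1).$$
So by \eqref{middle}, $\eta(i)=\eta(\tau+1-i)$ for $n\le i\le n'$.

The Macaulay expansion of $h(n')=p(n')+p(J+2)$ is that of $p(n')$ followed by terms
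$\binom jj$. Hence Green's theorem gives $\eta(n')\ge0$, and therefore $\eta(n)\ge0$. For
$i\ge n$ the function $\Delta p$ has maximal growth, and Macaulay's bound is a strictly
increasing function. So $\eta$ is non-decreasing on $[n,n']$. Being symmetric, it is a
constant $\eta\le\Delta p(n)$, and $A/\ell A$ has maximal growth on this interval.

Let $Q$ be the algebra defined by the equations of degree $\le n'$ of $A$. By Gotzmann's
theorems the ideal of $Q/\ell Q$ is $n$-regular, and $\dim(Q/\ell Q)_i=\Delta p(i)-\eta$ for
all $i\ge n$. Let $N\subset Q$ be the largest ideal of Krull dimension at most one, and put
$R'=Q/N$.

The module $N/\ell N$ has finite length and embeds in $Q/\ell Q$, so it vanishes in degrees
$\ge n$. Hence $\dim R'_i-\dim R'_{i-1}=\Delta p(i)-\eta$ for $i\ge n$. Since
$\dim R'_{n'}\le h(n')=p(n')+O(1)$, we get
\begin{equation}\label{errors}
\dim R'_i=p(i)+O(\sigma)\ \ (i\le\tau),\qquad\dim N_i=O(\sigma)\ \ (i\ge n').
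\end{equation}

Let $S\subset R'$ be a Noether normalization by linear forms, let $\ft$ be the $S$-torsion of
$R'$, and put $R=R'/\ft$. The Hilbert polynomial of $R'$ differs from $p$ by a polynomial of
degree at most one. So $R$ has rank $\rho$ and $\sum\mu_a\le C\sum\omega_a$. The algebra
$\Lambda$ is spanned by elements of $R$ of degree less than $\rho$. Hence $\mu_1>-\rho$ and
$\dim R_i\ge\rho\,s(i-\rho)$. In particular the slopes are bounded in terms of $C$.

The scheme $\operatorname{Proj}(Q/\ell Q)$ has bounded regularity, and its Hilbert polynomial
lies in a fixed finite set. So its arithmetic degree is $O(1)$, \cite{BM93}, Proposition 3.6.
The same bound holds for $R'$, because $R'$ has no associated prime of dimension $\le1$ and
$\ell$ is general. Each associated prime of $\ft$ contains a nonzero form of $S$ of degree at
most the degree of the prime. Thus $\ft$ is killed by a nonzero form $f\in S$ of degree
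$O(1)$.

\smallskip
{\bf Step 2.} Let $M=(0:_AN)$, an $R'$-module. For $1\le j\le J$,
\begin{equation}\label{generated}
\dim M_1=t+o(t),\qquad\dim R'_jM_1=t\,m(j)+o(t).
\end{equation}

By duality and \eqref{errors}, for $i\le J+1$ the subspace $M_i$ has a complement $U_i$ in
$A_i$ of dimension $O(\sigma)$. For $i\ge1$ we have $A_{i+1}=A_1M_i+U_1U_i$. So $R'_1M_i$
has codimension $O(\sigma^2)$ in $M_{i+1}$. Since $\dim R'_i=O(\sigma)$ for $i\le J$, the
subspace $R'_jM_1$ has codimension $O(\sigma^3)$ in $A_{j+1}$. Now $t$ has order
$\sigma^\delta$ and $\delta\ge4$, so \eqref{generated} follows from \eqref{start}.

\smallskip
{\bf Step 3.} Let $\fb$ be an ideal of $\Lambda$, and let $\fb'\supset\ft$ be the
corresponding homogeneous ideal of $R'$. For $1\le j\le J$ and large $\sigma$,
\begin{equation}\label{hall}
m(j)\le\dim(R'/\fb')_j+(\rho-\dim_K\Ann\fb)\,s(J).
\end{equation}

Let $\fa\subset R$ be the annihilator of the image of $\fb'_j$. Then $R/\fa$ has rank at most
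$\rho-\dim_K\Ann\fb$. It embeds in a sum of copies of $R(j)$, so its slopes are bounded above.
By (S2),
$$\dim\fa_i\ge(\dim_K\Ann\fb)\,s(i)-O(i^{\delta-1}).$$
Multiplication by $f$ embeds $\fa$, with a bounded shift, into the annihilator of $\fb'_j$ in
$R'$. Duality embeds $M_{j+1}$ in the dual of $R'_{\sigma-j}$, and $\fb'_jM_1$ is orthogonal
to this annihilator. By \eqref{errors},
\begin{equation}\label{capacity}
\dim\fb'_jM_1\le(\rho-\dim_K\Ann\fb)\,s(\sigma)+O(\sigma^{\delta-1}).
\end{equation}
On the other hand, $\dim R'_jM_1\le\dim(R'/\fb')_j\cdot\dim M_1+\dim\fb'_jM_1$, and
$\dim(R'/\fb')_j=O(1)$ by (S2). We divide by $t$ and use \eqref{generated}. Both sides of
\eqref{hall} are integers, so \eqref{hall} follows.

We now verify (c). Since $J\ge CW+4$, we have $m(1)=r(1)$ and $m(4)=p(4)$. Taking $\fb=0$ in
\eqref{hall} gives $\dim R_4\ge p(4)$. Let $\K$ be the kernel of
$R\otimes_\res M_1\to M/\ft M_1$, graded by the first factor. By \eqref{generated}, and by
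\eqref{capacity} for $\fb=0$,
$$\dim\K_j=t(\dim R_j-m(j))+o(t).$$
Multiplication by $x_0^3$ embeds $\K_1$ in $\K_4$. This gives the second inequality of (c).

\smallskip
{\bf Step 4.} If $J$ is large in terms of $C$, then (a) and (b) hold.

Let $\fb$ be a maximal ideal of $\Lambda$, of codimension $q$. The sheaf of $R'/\fb'$ has no
positive slope; otherwise, by (S1), its first Harder-Narasimhan step would have square zero.
For $j=J$, \eqref{hall} and (S2) give
$$\rho\,s(J)\le q(J+\kappa)^\delta/\delta!+(\rho-\dim_K\Ann\fb)\,s(J).$$
For large $J$ this means $\dim_K\Ann\fb\le q$. So $\Lambda$ is Gorenstein, and
$\dim_K\Ann\fb=\rho-\dim_K\fb$ for every ideal $\fb$.

Given an integer $0\le\theta\le CW$, choose $\theta'\in[\theta,\theta+\rho^2]$ such that no
slope lies in $(\theta'-\rho,\theta']$. By (S1) and $\mu_1>-\rho$, the step with slopes
greater than $\theta'$ is an ideal $\fb$. Let $q$ be its codimension. For $j=J-\theta$,
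\eqref{hall} and (S2) give
$$\sum_a\min\{s(J-\theta+C\omega_a),s(J)\}\le
\sum_{a\le q}\frac{(J-\theta+\mu_a+\kappa)^\delta}{\delta!}+(\rho-q)\,s(J).$$
We subtract $\rho\,s(J)$ and divide by $J^{\delta-1}/(\delta-1)!$ to obtain
$$\sum_a\min\{C\omega_a-\theta,0\}\le\sum_{a\le q}(\mu_a-\theta+\kappa)+O(1/J),$$
where the implied constant depends only on $\Omega$, $\delta$ and $C$. For large $J$ the
right-hand side is at most $\sum_a\min\{\mu_a-\theta,0\}+\kappa'$. This proves (b), and the
claim follows from Proposition~\ref{recognize}.
\end{proof}

\section{Admissible Hilbert functions.}\label{strata}

\begin{theorem}\label{main}
For every finite system $\Sys$ of polynomial equations with integer coefficients there is a
function $H:\mathbb N\to\mathbb N$ such that, for every infinite field $\res$, $H$ is the
Hilbert function of a curve singularity over $\res$ if and only if $\Sys$ has a solution in
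$\res$.
\end{theorem}

\begin{proof}
By Propositions~\ref{gorexist} and~\ref{gorconv} there is a symmetric sequence $h$, with
$h_0=1$ and $h_1\ge2$, that is a Gorenstein sequence exactly over the infinite fields in
which $\Sys$ has a solution. Take $H=H_D$ as in Theorem~\ref{reduction}.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item For every finite set $\Pi$ of primes there is a function that is the Hilbert function
of a curve singularity over $\res$ if and only if $\operatorname{char}\res\in\Pi$. There is
another one for which this holds if and only if $\operatorname{char}\res\notin\Pi$.
\item Some Hilbert function of a complex curve singularity is not the Hilbert function of any
curve singularity over $\mathbb R$, nor of any monomial curve.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $m$ be the product of the primes in $\Pi$. For (1) use the equations $m=0$ and $mX=1$.
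For (2) use $X^2+1=0$, and recall that the Hilbert function of a numerical semigroup ring
does not depend on the field.
\end{proof}

In the language of \cite{Eli07}, the non-emptiness of the moduli scheme ${\bf H}_{N,p}$ is
decided by numerical inequalities, while that of its Hilbert strata depends on the
characteristic.

We end by showing that the use of ultraproducts does not affect computability.

\begin{proposition}
A function $H$ as in Theorem~\ref{main} can be computed from $\Sys$. In particular, an
algorithm that recognizes the Hilbert functions of curve singularities over $\mathbb Q$
would decide whether a polynomial system has a rational solution.
\end{proposition}

\begin{proof}
Let $C,J,\sigma,D$ vary, subject only to the explicit conditions used in the proofs of
Propositions~\ref{gorexist} and~\ref{exist}. We obtain a recursively enumerable list of
eventually constant functions $H$. Each of them occurs over every infinite field in which
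$\Sys$ has a solution.

Let $e_0$ be the eventual value of $H$. For $m\ge1$ let $\varphi_{H,m}$ be the following
first-order sentence: there is a local $\res[x]/(x^m)$-algebra with residue field $\res$, free
of rank $e_0$, whose Hilbert function agrees with $H$ in degrees less than $m$. A curve
singularity with Hilbert function $H$ makes all the $\varphi_{H,m}$ true. Conversely, if
$\varphi_{H,m}$ holds in $\res_m$ for every $m$, then $H$ occurs over an ultraproduct of the
$\res_m$.

So for the function $H$ of Theorem~\ref{main} there is an $m$ such that $\varphi_{H,m}$
implies the solvability of $\Sys$ in all infinite fields. By the completeness theorem, a
search through $H$, $m$ and the proofs in the theory of infinite fields finds a pair with this
property. The function of any such pair satisfies Theorem~\ref{main}.
\end{proof}

\end{document}
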